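\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Compactness of Hecke Operators for Complex Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
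\maketitle

\begin{abstract}
Using $\C^*$-degenerations and a discrepancy estimate, we prove that the Hecke operators of the analytic Langlands correspondence are compact for every simple group and every complex curve of genus at least two. For $PGL_n$ their common kernel is zero, which gives the full compactness conjecture of Etingof--Frenkel--Kazhdan for these groups and curves.
\end{abstract}

\tableofcontents

\section{Introduction}

A recent direction in the Langlands program is the analytic correspondence of Etingof, Frenkel and Kazhdan \cite{EFK1,EFK2}, which builds on pro\-po\-sals of Kontsevich \cite{Ko}, Langlands and Teschner \cite{Te}. It is a spectral theory for a family of integral operators, and it rests on the conjecture that these operators are compact. We begin by fixing the terminology.

Let $X$ be a smooth complex projective curve of genus $g\ge2$, and let $G$ be a connected complex group with simple Lie algebra $\mathfrak g$. Let $\cB$ be the smooth stack of $G$-bundles on $X$. Its canonical bundle $K$ has fibres $K_E=\det R\Gamma(X,\ad E)$. The stable bundles whose automorphism group is the centre $Z(G)$ form a dense open substack, with smooth moduli space $M$ \cite{Fa}. For a line bundle $N$, we write $|N|^s$ for the real line bundle whose transition functions are the $s$-th powers of the moduli of those of $N$. Thus $|K|^2$ is the bundle of densities. We denote by $\cH$ the Hilbert space of square integrable half-densities on $M$, that is, of $L^2$ sections of $|K|\otimes\C$.

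Fix $x\in X$, a local coordinate $z$ at $x$ and a dominant coweight $\lambda$. Let $Z_\lambda$ be the stack of pairs of bundles $(E,E')$ identified away from $x$, in relative position $\lambda$ at $x$. The two projections $q_1,q_2:Z_\lambda\to\cB$ are smooth. The fibre $\Gr_\lambda(E)$ of $q_1$ is a copy of the orbit $\Gr_\lambda$ in the affine Grassmannian. Put
\[
\cA=\ad E,\qquad \cA'=\ad E',\qquad \cW=\cA\cap\cA'.
\]
The tangent space of $\Gr_\lambda(E)$ at $E'$ is $\cA/\cW$. If $(\,,\,)$ is the Killing form, the pairing $\operatorname{Res}_x(a,a')\,dz$ identifies the dual space with $\cA'/\cW$. This gives the isomorphism of Beilinson and Drinfeld \cite{BD}:
\begin{equation}\label{BD}
K_{E'}\cong K_E\otimes K_{\Gr_\lambda(E)}^{\otimes2}.
\end{equation}
So a half-density restricts to a density on $\Gr_\lambda(E)$ with values in $|K_E|$.

\begin{definition}[\cite{EFK2}]
The Hecke operator is
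\[
(H_\lambda(x)\psi)(E)=\int_{E'\in\Gr_\lambda(E)}\psi(E'),
\]
where $\psi$ is extended by zero to the bundles outside $M$.
\end{definition}

A different coordinate $z$ multiplies $H_\lambda(x)$ by a positive constant. We write $\lambda^*=-w_0\lambda$ for the dual coweight.

\begin{conj}[Etingof--Frenkel--Kazhdan \cite{EFK2}]
The $H_\lambda(x)$, $\lambda\ne0$, are commuting compact normal operators on $\cH$, with $H_\lambda(x)^*=H_{\lambda^*}(x)$. The intersection of their kernels is zero.
\end{conj}

The conjecture was posed over every local field, and also for bundles with parabolic structures. It was proved in \cite{EFK3} for $PGL_2$ on $\mathbb P^1$ with parabolic points, where there are explicit formulas for the operators. For curves of genus at least two, to our knowledge, even boundedness has not been established. In this paper we prove the following.

\begin{theorem}\label{main}
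Let $X$ and $G$ be as above.
\begin{enumerate}
\item For $\psi\in\cH$, the integral defining $H_\lambda(x)\psi$ converges absolutely almost everywhere. The operators $H_\lambda(x)$ are bounded, they commute, and $H_\lambda(x)^*=H_{\lambda^*}(x)$.
\item If $\lambda\ne0$, then $H_\lambda(x)$ is compact.
\item If $G=PGL_n$, then $\bigcap_{x\in X}\ker H_{\omega_1}(x)=0$, where $\omega_1$ is the first fundamental coweight.
\end{enumerate}
\end{theorem}

The spectral theorem then gives:

\begin{cor}
The space $\cH$ is the orthogonal sum of the common kernel of the $H_\lambda(x)$, $\lambda\neq0$, and of finite dimensional joint eigenspaces. For $G=PGL_n$ the conjecture holds, and $\cH$ has an orthonormal basis of Hecke eigenfunctions with finite multiplicities.
\end{cor}

\begin{remark}
We do not prove that the common kernel vanishes for other groups. We also do not treat other local fields, parabolic structures, or the conjectural description of the spectrum by opers.
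\end{remark}

The difficulty is that $M$ is not compact and that Hecke modifications leave it. We therefore work on the whole stack, with the integration procedure of \cite{GK,BK}.

\begin{definition}
A \emph{chart} is a smooth morphism $p:Y\to\cB$ from a variety, not necessarily connected. A \emph{test section} on $Y$ is a nonnegative, continuous, compactly supported section $f$ of
\[
|K_Y|^2\otimes p^*|K|^{-1}=|K_{Y/\cB}|^2\otimes p^*|K|.
\]
For $E\in M$ let $Y_E=Y\times_\cB\{E\}$, and put $[f](E)=\int_{Y_E}f$. This is a half-density on $M$ with values in $[0,\infty]$. We use the same notation for nonnegative Borel sections.
\end{definition}

Theorem \ref{main} rests on the fact that one of these half-densities dominates all the others.

\begin{theorem}\label{domination}
There are a quasi-compact open substack $\cU\subset\cB$ and a test section $f_0$ such that $\Psi=[f_0]$ is positive on $M$, and every test section $f$ on a chart $p:Y\to\cB$ has the following properties.
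\begin{enumerate}
\item[(a)] $[f]\le C\Psi$ on $M$, for a constant $C=C(f)$.
\item[(b)] For each $\epsilon>0$ there is a neighbourhood $O$ of $p^{-1}(\cB\setminus\cU)$ in the classical topology with $[1_Of]\le\epsilon\Psi$ on $M$.
\end{enumerate}
\end{theorem}

This is useful only if $\Psi$ is finite, which is the content of the next lemma.

\begin{lem}\label{L2}
For every test section $f$, the half-density $[f]$ belongs to $\cH$.
\end{lem}

Lemma \ref{L2} proves, over $\C$, the conjecture of Braverman and Kazhdan \cite{BK} that Schwartz half-densities on $\cB$ are square integrable. See \cite{BKP,KP} for earlier results in rank two.

Our method resembles C.~Li's proof that the Ding energy of a K-semistable Fano manifold is bounded below \cite{Li}. That proof carries an estimate along a $\C^*$-degeneration. Its technical core is the control of fibre integrals of adapted volume forms. Discrepancies on a log resolution show that a neighbourhood of the bad locus has uniformly small mass, and away from that locus the family is smooth. A Hecke operator is a fibre integral of the same kind, over a family of log terminal Fano varieties. Here the central fibre of the degeneration is a split bundle. The bound on discrepancies, which Li obtains from inversion of adjunction, is supplied by Riemann--Roch.

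We borrow from other work. The contraction onto a deep Harder--Narasimhan stratum is due to Drinfeld and Gaitsgory \cite{DG}. Chains of elementary modifications go back to Langton \cite{La}. Lemma \ref{L2} is an analogue of the temperedness criterion of Benoist and Kobayashi \cite{BeKo}.

Section \ref{prelim} collects the facts we need. In Section \ref{proofs} we prove Theorem \ref{domination} and the first two parts of Theorem \ref{main}, assuming Lemma \ref{L2}. That lemma is proved in Section \ref{lemma}. The last section gives examples: it treats $PGL_n$, which completes Theorem \ref{main}, and shows that the ground state defines a positive current.

\section{Preliminary results}\label{prelim}

Compactness, neighbourhoods and supports refer to the classical topology, and ``quasi-compact'' refers to the Zariski topology. We use the following known results.

\begin{itemize}
\item (Harder--Narasimhan strata \cite{AB,Sch}.) Each bundle $E$ has a canonical reduction to a parabolic subgroup $P_0$, and a type $\mu$, which is a dominant rational coweight. The induced filtration of $\ad E$ has semistable pieces, with slopes $0$ or $\alpha(\mu)$ for roots $\alpha$. The types $\le\mu$ are finite in number, and the corresponding bundles form a quasi-compact open substack. The bundles of type $\mu$ form a smooth locally closed substack. Its tangent space at $E$ is the image of $H^1(X,\mathfrak p_{0,E})$ in $H^1(X,\ad E)$.

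\item (Equivariant charts \cite{AHR}.) Given a subgroup $\C^*\subset\operatorname{Aut}(E)$, there are a smooth affine $\C^*$-variety $Y$, a fixed point $w$, and a smooth morphism $[Y/\C^*]\to\cB$ sending $w$ to $E$, such that $T_wY\cong H^1(X,\ad E)$ equivariantly.

\item (Schubert varieties \cite{BD,Zhu}.) The closure $\overline{\Gr}_\lambda$ is a normal projective Gorenstein variety with rational singularities, hence is log terminal. The complement of $\Gr_\lambda$ has codimension at least two. So \eqref{BD} extends to the stack $\overline Z_\lambda$ of modifications of type $\le\lambda$. Both projections $\overline Z_\lambda\to\cB$ are locally trivial on charts. A continuous section of $|K_{\overline{\Gr}_\lambda}|^2$ is bounded on a resolution, so it has finite mass. These are the adapted volume forms of \cite{Li}.

\item (Uniformization \cite{DS}.) Every bundle is trivial on $X\setminus\{x\}$. So the countably many projective varieties $\overline{\Gr}_\lambda$ cover $\cB$, with constructible images, and finitely many of them cover a given quasi-compact substack. Since smooth maps are open, a quasi-compact substack lies in the image of a compact subset of a chart.
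\end{itemize}

The next lemma allows us to change charts. We apply it to the stacks $\cB$ and $\overline Z_\lambda$.

\begin{lem}\label{change}
Let $p:Y\to\mathcal Z$ and $p':Y'\to\mathcal Z$ be smooth morphisms from varieties to one of these stacks, and let $N$ be a line bundle on $\mathcal Z$. Let $f\ge0$ be a continuous compactly supported section of $|K_{Y/\mathcal Z}|^2\otimes p^*|N|$. Let $Y'_0\subset Y'$ be a classical open set whose image contains $p(\supp f)$.

Then there is a section $f'$ of the same kind on $Y'$, supported in $Y_0'$, which has the same integral as $f$ over the fibre of each point of $\mathcal Z$. Moreover, let $\mathcal Y\subset\mathcal Z$ be closed, and let $O'$ be an open neighbourhood of $p'^{-1}(\mathcal Y)$. Then there is an open neighbourhood $O$ of $p^{-1}(\mathcal Y)$ such that the fibre integrals of $1_Of$ are at most those of $1_{O'}f'$.
\end{lem}

\begin{proof}
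Both projections $r,r'$ of $I=Y\times_{\mathcal Z}Y'$ are smooth, so they are locally products. The set $r(r'^{-1}Y_0')$ contains $\supp f$. By a partition of unity, $f=r_*\tilde f$ for some continuous $\tilde f\ge0$ with compact support in $r'^{-1}Y_0'$. Put $f'=r'_*\tilde f$ and
\[
O=Y\setminus r(\supp\tilde f\setminus r'^{-1}O').
\]
Both assertions follow from Tonelli's theorem.
\end{proof}

The following identities are those of \cite{EFK2}. We need them for nonnegative half-densities, for which there is no issue of convergence.

\begin{prop}\label{formal}
For nonnegative measurable $\phi,\psi$ we have
\[
\int_M\phi\,H_\lambda(x)\psi=\int_M\psi\,H_{\lambda^*}(x)\phi.
\]
Almost everywhere, $H_\lambda(x)H_\mu(x)\psi=H_{\lambda+\mu}(x)\psi$, and
\[
H_\lambda(x)H_\mu(y)\psi=H_\mu(y)H_\lambda(x)\psi\qquad(x\ne y).
\]
\end{prop}

\begin{proof}
The canonical bundle of $Z_\lambda$ is $\det R\Gamma(\cW)$. So \eqref{BD} is equivalent to an isomorphism $K_{Z_\lambda}^{\otimes2}\cong q_1^*K\otimes q_2^*K$, which is symmetric in $E$ and $E'$ up to sign. This gives the first identity.

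For the second, the convolution map is birational onto $\overline{\Gr}_{\lambda+\mu}$. Over $\Gr_{\lambda+\mu}$ the three bundles are given by $1,z^\lambda,z^{\lambda+\mu}$ in a suitable trivialization, and one sees root by root that \eqref{BD} is multiplicative. At distinct points the modifications are independent. Tonelli's theorem applies in each case, and the smooth maps $q_i$ pull null sets back to null sets.
\end{proof}

\begin{prop}\label{dominant}
Let $\cU\subset\cB$ be open and quasi-compact, and let $\lambda\ne0$. There is $r\geq1$ such that, for every $E\in\cU$, the map $\Gr_{r\lambda}(E)\to\cB$ is smooth on a dense open set.
\end{prop}

\begin{proof}
The tangent map at $E'$ is the connecting map
\[
\cA/\cW=(\cA+\cA')/\cA'\longrightarrow H^1(\cA').
\]
Its cokernel $H^1(\cA+\cA')$ is dual to $H^0(\cW\otimes K_X)$.

Fix $E$ and trivialize it on a Zariski neighbourhood of $x$. The field $\C((z))$ has infinite transcendence degree over $\C(X)$. So we can choose $\gamma\in G(\C[[z]])$ which is a generic point of $G$ over $\C(X)$. Let $E'_r$ be the modification given by $\gamma z^{r\lambda}$. The corresponding sheaves $\cW_r$ decrease with $r$. Their completions at $x$ intersect in $\operatorname{Ad}(\gamma)\mathfrak p[[z]]$, for a proper parabolic subalgebra $\mathfrak p$.

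An element of $\mathfrak g\otimes\C(X)$ which lies in this generic conjugate of $\mathfrak p$ lies in every conjugate. It is therefore zero, because $\mathfrak g$ is simple. So the finite dimensional spaces $H^0(\cW_r\otimes K_X)$ vanish for large $r$.

The set of $E$ for which $\Gr_{r\lambda}(E)\to\cB$ is smooth at some point is open, since $q_1$ is open. It increases with $r$, since $\cW_r$ decreases for each fixed $\gamma$. By quasi-compactness one $r$ serves for all of $\cU$. Finally, $\Gr_{r\lambda}$ is irreducible.
\end{proof}

\section{Proof of Theorem \ref{main} and Theorem \ref{domination}}\label{proofs}

\begin{proof}[Proof of Theorem \ref{domination}]
\textbf{Step 1: Reduction to a local statement.} Only finitely many types $\mu$ satisfy $\alpha(\mu)\le2g-2$ for all simple roots $\alpha$. Let $\cU$ be a quasi-compact open substack containing all bundles of these types. By uniformization there is a test section $f_0$, on a chart $Y_0$, which is positive at some point above each bundle of $\cU$. Then $\Psi=[f_0]$ is positive on $M$.

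Call a test section \emph{tame} if it satisfies (a) and (b). Call a bundle tame if some tame test section is positive at a point above it. We first note:
\begin{equation}\label{local}
\text{if every bundle in }p(\supp f)\text{ is tame, then }f\text{ is tame.}
\end{equation}
Indeed, by compactness, finitely many tame sections suffice to cover $p(\supp f)$. They form one tame section $f_1$ on the disjoint union of their charts. Lemma \ref{change} moves $f$ to a section $f'$ with compact support in $\{f_1>0\}$, and then $f'\le Cf_1$. The two assertions of that lemma give (a) and (b).

It remains to show that every bundle is tame. This holds for $E\in\cU$: multiply $f_0$ by a cut-off function supported above $\cU$. For $E\notin\cU$ we argue by induction, and assume that all bundles of smaller type are tame.

\smallskip
\textbf{Step 2: The degeneration.} Let $E\notin\cU$ have type $\mu$, and choose a simple root $\alpha$ with $\alpha(\mu)>2g-2$. Let $P\supset P_0$ be the maximal parabolic subgroup attached to $\alpha$, let $L$ be its Levi factor, and let $E_L$ be the induced $L$-bundle. The centre of $L$ gives a grading
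\[
\ad(E_L\times^LG)=\bigoplus_{j}\cA_j,\qquad \cA_{-j}=\cA_j^*.
\]
For $j>0$, the bundle $\cA_j$ is an iterated extension of semistable bundles of slope $>2g-2$. Therefore
\begin{equation}\label{vanish}
H^1(\cA_j)=0,\qquad H^0(\cA_{-j})=0\qquad(j>0).
\end{equation}
The first vanishing implies $E\cong E_L\times^LG$. So $\operatorname{Aut}(E)$ contains a group $\C^*$, and we let $t\in\C^*$ act on $\cA_j$ by $t^{-j}$.

Take an equivariant chart $(Y,w)$ for this action, and denote the action by $c_t$. By \eqref{vanish},
\[
T_wY=H^1(\cA_0)\oplus\bigoplus_{j>0}H^1(\cA_{-j})
\]
has nonnegative weights. Choose coordinates $(y,v)$ at $w$ which are eigenfunctions, with $y$ of weight zero and $v$ of positive weights. A small closed polydisc $\Pi$ is preserved by $c_t$ for $0<t\le1$. As $t\to0$, the bundle at $(y,v)$ degenerates to the bundle at $(y,0)$.

The locus of type $\mu$ in $Y$ is smooth and invariant. Its tangent space at $w$ lies in $H^1(\cA_0)$, because $\mathfrak p_{0,E}\subset\bigoplus_{j\ge0}\cA_j$. So near $w$ this locus is pointwise fixed, and it lies in $\{v=0\}$. If $\Pi$ is small, all points near $\Pi$ with $v\ne0$ therefore have type smaller than $\mu$. They are tame by induction.

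\smallskip
\textbf{Step 3: The weight on the central fibre.} Let $\omega$ be the coordinate volume form, and let $\kappa$ be a generator of $p^*K$ near $w$ which is an eigenvector. Put
\[
a=\sum_{j>0}j\,h^1(\cA_{-j}),\qquad b=\sum_{j>0}j\,h^0(\cA_j).
\]
Then $c_t^*\omega=t^a\omega$. Since $K_E^{-1}=\det H^1\otimes(\det H^0)^{-1}$, we also have $c_t^*\kappa=t^{a+b}\kappa$. So the section $s=|\omega|^2/|\kappa|$ satisfies $c_t^*s=t^{e}s$, with $e=a-b$. By \eqref{vanish} and Riemann--Roch,
\[
e=-\sum_{j>0}j\bigl(\chi(\cA_j)+\chi(\cA_{-j})\bigr)=(2g-2)\sum_{j>0}j\operatorname{rk}\cA_j>0.
\]

The map $p$ is invariant under $c_t$. Hence $[1_{c_tA}\,s]=t^e[1_A\,s]$ for Borel sets $A\subset\Pi$. Let $\Sigma=\Pi\setminus c_{1/2}\Pi$. Its closure is compact and avoids $\{v=0\}$, so $[1_\Sigma\,s]\le C\Psi$ by \eqref{local}. The sets $c_{2^{-i}}\Sigma$, $i\geq0$, cover $\Pi\setminus\{v=0\}$. No point of $\{v=0\}$ lies above $M$, since these bundles have infinitely many automorphisms. Summing a geometric series, we get
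\begin{equation}\label{small}
[1_{c_t\Pi}\,s]\le C't^e\,\Psi\qquad(0<t\le1).
\end{equation}

Now let $f\le s$ be a test section supported in $\Pi$ and positive at $w$. The case $t=1$ of \eqref{small} gives (a). For (b), use a cut-off in $v$ to write $f=f_1+f_2$, with $f_1$ supported in $c_t\Pi$ and $f_2$ supported in $\{v\ne0\}$. For small $t$ we have $[f_1]\le\frac\epsilon2\Psi$. The section $f_2$ is tame by \eqref{local}, so $[1_Of_2]\le\frac\epsilon2\Psi$ for a suitable $O$. Thus $E$ is tame.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, parts 1 and 2]
By Lemma \ref{L2}, $\Psi$ is finite almost everywhere. So $m=\Psi^2$ is a finite measure on $M$ in the Lebesgue class. We write $H=H_\lambda(x)$.

\smallskip
\textbf{Step 1: $H\Psi$ as a fibre integral.} Pull $f_0$ back to $Y_0\times_{\cB,q_2}\overline Z_\lambda$. This space is proper over $Y_0$, so the support stays compact. Choose a chart $p:Y\to\cB$ so large that
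\[
W=Y\times_{\cB,q_1}\overline Z_\lambda
\]
covers the image of this support in $\overline Z_\lambda$. Lemma \ref{change}, with $N=q_2^*K$, gives a continuous compactly supported section $\nu\ge0$ of $|K_{Y/\cB}|^2\otimes q_2^*|K|$ on $W$. Its integral over the fibre of a point $(E,E')$ with $E'\in M$ is $\Psi(E')$.

The projection $\pi:W\to Y$ is locally trivial with fibre $\overline{\Gr}_\lambda$. By \eqref{BD}, $\nu$ is a continuous family of adapted volume forms on the fibres, with values in $|K_{Y/\cB}|^2\otimes p^*|K|$. By dominated convergence, $\pi_*(\eta\nu)$ is a test section for every continuous $\eta\ge0$ on $W$. For a Borel set $A\subset M$, Tonelli's theorem gives, at every point of $M$,
\begin{equation}\label{fibre}
H(1_A\Psi)=\bigl[\pi_*(1_{q_2^{-1}A}\,\nu)\bigr].
\end{equation}

\smallskip
\textbf{Step 2: Boundedness.} Put $f=\pi_*\nu$. By \eqref{fibre} and Theorem \ref{domination}(a),
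\begin{equation}\label{schur}
H_\lambda(x)\Psi\le[f]\le C\Psi,\qquad\text{and likewise}\qquad H_{\lambda^*}(x)\Psi\le C\Psi.
\end{equation}
Let $\phi=u\Psi$ and $\psi=u'\Psi$ be nonnegative elements of $\cH$. The Cauchy--Schwarz inequality on $Z_\lambda$ and Proposition \ref{formal} give
\[
\Bigl(\int_M\phi\,H\psi\Bigr)^2\le\int_Mu^2\,\Psi\,H_\lambda(x)\Psi\cdot\int_Mu'^2\,\Psi\,H_{\lambda^*}(x)\Psi\le C^2\|\phi\|^2\|\psi\|^2.
\]
This is Schur's test. It proves absolute convergence and boundedness. The rest of part 1 now follows from Proposition \ref{formal}. In particular $H$ is normal.

A normal operator is compact if one of its powers is compact, and $H^r=H_{r\lambda}(x)$. So for part 2 we may assume, by Proposition \ref{dominant}, that $\Gr_\lambda(E)\to\cB$ is generically smooth for all $E\in\cU$.

\smallskip
\textbf{Step 3: Uniform absolute continuity.} We claim that for each $\epsilon>0$ there is $\delta>0$ such that
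\begin{equation}\label{uac}
m(A)<\delta\quad\Longrightarrow\quad H(1_A\Psi)\le3\epsilon\Psi\ \text{ on }M.
\end{equation}
We split the integral \eqref{fibre} into three parts.

First, Theorem \ref{domination}(b) gives an open neighbourhood $O$ of $p^{-1}(\cB\setminus\cU)$ with $[1_Of]\le\epsilon\Psi$. The set $D=\supp f\setminus O$ is compact and lies above $\cU$. By Theorem \ref{domination}(a), we can fix a test section $f_1$ on $Y$ which is positive on $\supp f$ and satisfies $[f_1]\le\Psi$.

Second, let $W^\circ\subset W$ be the open set where $\pi$ is smooth, $q_2$ takes values in $M$, and $(\pi,q_2):W^\circ\to Y\times M$ is a submersion. It has full measure in every fibre above $D$. Choose continuous functions $\eta_i\geq0$ with compact support in $W^\circ$ which increase to $1_{W^\circ}$. The continuous sections $\pi_*((1-\eta_i)\nu)$ decrease to zero on $D$. By Dini's theorem, some $\eta=\eta_i$ satisfies
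\[
\pi_*((1-\eta)\nu)\le\epsilon f_1\quad\text{on }D.
\]

Third, the push-forward of $\eta\nu$ to $Y\times M$ is continuous and has compact support. So $\pi_*(1_{q_2^{-1}A}\,\eta\nu)\le\epsilon f_1$ on $D$ as soon as $m(A)$ is small.

Together these estimates give $\pi_*(1_{q_2^{-1}A}\,\nu)\le1_Of+2\epsilon f_1$ on $Y$. Now \eqref{uac} follows from \eqref{fibre}.

\smallskip
\textbf{Step 4: Compactness.} Identify $\cH$ with $L^2(m)$ by $u\mapsto u\Psi$. By \eqref{uac}, the measures $A\mapsto H(1_A\Psi)(E)/\Psi(E)$ are absolutely continuous with respect to $m$. So $H$ has a measurable kernel $k(E,E')\ge0$. By \eqref{schur}, its integral in either variable is at most $C$.

For almost every $E$, the set $\{E':k(E,E')>R\}$ has measure at most $C/R$. If $R>C/\delta$, then \eqref{uac} shows that the kernel $k1_{\{k>R\}}$ has integral at most $3\epsilon$ in $E'$. Its integral in $E$ is at most $C$. By Schur's test, it defines an operator of norm at most $\sqrt{3C\epsilon}$. The remaining kernel $k1_{\{k\le R\}}$ is Hilbert--Schmidt, because $m$ is finite. Hence $H$ is a norm limit of compact operators.
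\end{proof}

\section{Proof of Lemma \ref{L2}}\label{lemma}

\textbf{Step 1: Reduction to a discrepancy.} By a partition of unity, we may assume that $f$ lives on an affine chart $Y$ on which $K_Y$ and $p^*K$ have generators $\omega$ and $\kappa$. Let $Y',\omega',\kappa'$ be a second copy of these data, and put $I=Y\times_\cB Y'$. This is a smooth variety, affine over $Y\times Y'$. It carries the nowhere vanishing $2$-canonical form
\[
\Omega=\frac{\omega\omega'}{\kappa}\cdot\frac{\omega\omega'}{\kappa'}.
\]
By Tonelli's theorem, $\int_M[f]^2$ is bounded by a constant times the integral of $|\Omega|$ over the preimage of the compact set $\supp f\times\supp f$.

Choose a smooth variety $\bar I\supset I$, proper over $Y\times Y'$, such that $\bar I\setminus I$ is a divisor with simple normal crossings. In adapted coordinates, $|\Omega|$ is a smooth density times $\prod|w_F|^{\operatorname{ord}_F\Omega}$. So it suffices to prove that every boundary component $F$ satisfies
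\begin{equation}\label{discrepancy}
\operatorname{ord}_F\Omega+2>0.
\end{equation}

Let $R$ be the local ring of $F$, with uniformizer $\varpi$ and fraction field $\mathbb K$. The maps to $Y$ and $Y'$ give two $G$-bundles $\mathcal E,\mathcal E'$ on the regular surface $X_R$, which are identified over $X_{\mathbb K}$. In this section $\cA,\cA'$ denote their adjoint bundles. They are self-dual lattices in the same bundle on $X_{\mathbb K}$. That bundle has no sections, since the generic point of $I$ lies above $M$. Put
\[
\cW=\cA\cap\cA',\qquad \cS=\cW^*=(\cA+\cA')^{**},\qquad \cQ=\cS/(\cA+\cA').
\]
The sheaves $\cW$ and $\cS$ are reflexive, hence locally free. The sheaf $\cQ$ has finite length $c$. Except for generic lengths, all lengths and Euler characteristics are taken over $R$.

Let $\ell$ be the length of $\cS/\cA$ at the generic point of the special fibre. We have $\ell>0$. Otherwise $\cA=\cA'$. Since $\operatorname{Isom}(\mathcal E,\mathcal E')\to\operatorname{Isom}(\cA,\cA')$ is finite, the identification of $\mathcal E$ with $\mathcal E'$ would then extend over $X_R$. This is impossible, because $F$ lies in the boundary. We will prove
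\begin{equation}\label{target}
\operatorname{ord}_F\Omega+2\ge(2g-2)\ell,
\end{equation}
which gives \eqref{discrepancy}.

\medskip
\textbf{Step 2: A lattice containing the logarithmic vector fields.} Let $T^{\log}$ be the free $R$-module of $\C$-derivations $\partial$ of $R$ with $\partial\varpi\in\varpi R$. Evaluated on a generator of $(\det T^{\log})^{\otimes2}$, the form $\Omega$ has valuation $\operatorname{ord}_F\Omega+2$.

Locally on $X_R$, each $\partial\in T^{\log}$ lifts to an invariant vector field $\nabla$ on $\mathcal E$, and to one $\nabla'$ on $\mathcal E'$. The difference $\nabla-\nabla'$ is a local section of $\cA[1/\varpi]$. Let $\cN$ be the sheaf generated by $\cA+\cA'$ and all these differences. In Step 4 we prove
\begin{equation}\label{half}
\cN\subset\cS,\qquad \operatorname{length}(\cS/\cN)\ge c/2.
\end{equation}

Let $T_Y$ and $T_{Y'}$ denote the tangent bundles pulled back to $R$. The Kodaira--Spencer maps $T_Y\to H^1(\cA)$ and $T_{Y'}\to H^1(\cA')$ are surjective, because the charts are smooth. The map $H^1(\cA)\oplus H^1(\cA')\to H^1(\cN)$ is also surjective, because $\cN/(\cA+\cA')$ has finite support. Taking the difference of the two composite maps, we get an exact sequence
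\[
0\to\Lambda\to T_Y\oplus T_{Y'}\to H^1(\cN)\to0,
\]
in which $\Lambda$ is a lattice in the tangent space of $I$ over $\mathbb K$. The two Kodaira--Spencer cocycles of $\partial$ are $\nabla_i-\nabla_j$ and $\nabla'_i-\nabla'_j$. They differ by the coboundary of the cochain $\nabla_i-\nabla_i'$, which has values in $\cN$. Hence $T^{\log}\subset\Lambda$.

We now take determinants of $R$-modules. A torsion module of length $l$ has determinant $\varpi^{-l}R$. Since $H^0(\cA)=H^0(\cN)=0$, the cohomology sequence of $\cA\subset\cN$ gives
\[
\det H^1(\cN)=\varpi^{\chi(\cN/\cA)}\det H^1(\cA),
\]
and $\kappa^{-1}$ generates $\det H^1(\cA)$. So $\omega\omega'/\kappa$ has valuation $-\chi(\cN/\cA)$ on a generator of $\det\Lambda$. The same holds for $\kappa'$ and $\cA'$. Therefore
\begin{equation}\label{lattice}
\operatorname{ord}_F\Omega+2\ge-\chi(\cN/\cA)-\chi(\cN/\cA').
\end{equation}

\medskip
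\textbf{Step 3: Riemann--Roch.} Dualizing the inclusion $\cA\subset\cS$ gives $\cA/\cW=\mathcal Ext^1(\cS/\cA,\cO)$. The relative canonical bundle of $X_R$ has degree $2g-2$. So Serre duality yields
\[
\chi(\cS/\cA)+\chi(\cA/\cW)=-(2g-2)\ell.
\]
The sheaf $\cA/\cW\cong(\cA+\cA')/\cA'$ has colength $c$ in $\cS/\cA'$. Hence
\[
\chi(\cN/\cA)+\chi(\cN/\cA')=-(2g-2)\ell+c-2\operatorname{length}(\cS/\cN).
\]
Together with \eqref{half} and \eqref{lattice}, this proves \eqref{target}.

\medskip
\textbf{Step 4: Proof of \eqref{half}.} We show that the image of $\cN$ in $\cQ$ is isotropic for a perfect pairing. Work in the local ring $\cO$ of $X_R$ at a closed point, with maximal ideal $\mathfrak m=(\zeta,\varpi)$. Recall that
\[
H^2_{\mathfrak m}(\cO)=\cO[1/\zeta\varpi]\big/\bigl(\cO[1/\zeta]+\cO[1/\varpi]\bigr).
\]
For $\sigma,\tau\in\cS$, write $\sigma=a+a'$ and $\tau=b+b'$, with $a,b\in\cA[1/\zeta]$ and $a',b'\in\cA'[1/\zeta]$. Define
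\begin{equation}\label{pairing}
\{\sigma,\tau\}=(\sigma,b)=(a',b)=-(a,b')\quad\text{in }H^2_{\mathfrak m}(\cO).
\end{equation}
The three expressions agree, because $(a,b)$ and $(a',b')$ lie in $\cO[1/\zeta]$, and $(\sigma,\tau)$ lies in $\cO[1/\varpi]$. They show that the pairing is well defined and descends to $\cQ$.

The free resolution $0\to\cW\to\cA\oplus\cA'\to\cS\to\cQ\to0$ gives an injective connecting map $\cQ\to H^2_{\mathfrak m}(\cW)$. Up to sign, it sends $\tau$ to the class of $b$. Since $\cS=\cW^*$, the pairing is nondegenerate in $\tau$. By Matlis duality it is perfect. So an isotropic submodule of $\cQ$ has at most half the length of $\cQ$.

Next we join the two lattices by a chain. Put
\[
V_i=\cA\cap\varpi^i\cA'\qquad(i\in\mathbb Z).
\]
These modules are reflexive, hence free, and $\varpi V_i\subset V_{i+1}\subset V_i$. We have $V_i=\cA$ for $i\ll0$, and $V_i=\varpi^i\cA'$ for $i\gg0$. The quotient $V_i/V_{i+1}$ has projective dimension at most one, so it is free over the discrete valuation ring $\cO/\varpi$. Thus $V_i$ has a basis $(e_k)$ such that $V_{i+1}$ has a basis whose $k$-th element is $e_k$ or $\varpi e_k$.

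Let $\partial\in T^{\log}$. The lift $\nabla_i$ of $\partial$ to $V_i$ which kills the $e_k$ also preserves $V_{i+1}$, because $\partial$ is logarithmic. Hence $\nabla_{i-1}-\nabla_i\in\End V_i$. Also $\nabla$ preserves $V_i$ for $i\ll0$, and $\nabla'$ preserves $V_i$ for $i\gg0$. So $\sigma=\nabla-\nabla'$ acts in the adjoint representation by a finite sum
\begin{equation}\label{chain}
\ad\sigma=\sum_i\sigma_i,\qquad\sigma_i\in\End V_i.
\end{equation}

Over the principal ideal domain $\cO[1/\zeta]$, choose a basis $(u_k)$ of $\cA$ such that $(\varpi^{n_k}u_k)$ is a basis of $\cA'$. Then $V_i$ has the basis $\varpi^{\max(0,i+n_k)}u_k$. So $\End V_i$ consists of the matrices whose $(k,l)$ entry has $\varpi$-adic valuation at least
\[
\max(0,i+n_k)-\max(0,i+n_l).
\]
For each entry this bound is a monotone function of $i$. Sorting the entries by the direction of monotonicity, we write $\sigma_i=a_i+a_i'$, where
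\[
a_i\in\End V_h[1/\zeta]\ \text{ for all }h\le i,\qquad a_i'\in\End V_h[1/\zeta]\ \text{ for all }h\ge i.
\]
In particular $a_i\in\End\cA[1/\zeta]$ and $a'_i\in\End\cA'[1/\zeta]$.

The orthogonal projection $\End\mathfrak g\to\mathfrak g$ for the trace form is $G$-equivariant. So it maps $\End\cA$ to $\cA$, and $\End\cA'$ to $\cA'$. Applying it to \eqref{chain} gives $\sigma\in(\cA+\cA')[1/\zeta]$. Since $\sigma$ also lies in $\cA[1/\varpi]$, we get $\sigma\in\cS$. This is the first half of \eqref{half}.

Formula \eqref{pairing} makes sense for $\End\cA$ and $\End\cA'$ with the trace form, and again it does not depend on the decomposition. It restricts to our pairing, because the Killing form is the trace form of the adjoint representation. Let $\tau$ be a second difference of lifts, with $\ad\tau=\sum\tau_j$ and $\tau_j=b_j+b_j'$ as above. There are two cases.
\begin{enumerate}
\item[Case 1:] $i\le j$. Then $a_i'$ and $b_j$ both lie in $\End V_i[1/\zeta]$, so $\tr(a_i'b_j)\in\cO[1/\zeta]$.
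\item[Case 2:] $i>j$. Then $a_i$ and $b_j'$ both lie in $\End V_j[1/\zeta]$, so $\tr(a_ib_j')\in\cO[1/\zeta]$.
\end{enumerate}
In both cases $\{\sigma_i,\tau_j\}=0$ by \eqref{pairing}. Hence $\{\sigma,\tau\}=0$, and $\cN/(\cA+\cA')$ is isotropic. Summing over the support of $\cQ$ gives \eqref{half}, and Lemma \ref{L2} is proved. \qed

\section{Examples}

\begin{enumerate}
\item (The group $PGL_n$.) Here the identity operator can be recovered from $n$ colliding modifications. The argument is a form of Harish-Chandra's limit formula. We write $H(x)=H_{\omega_1}(x)$, with the convention that it integrates over the subsheaves of colength one at $x$.

\begin{proof}[Proof of Theorem \ref{main}, part 3]
Let $\Delta\subset X$ be a coordinate disc. Suppose that $\psi\in\cH$ satisfies $H(x)\psi=0$ for all $x\in\Delta$. For each test section $f$ on a chart $p:Y\to\cB$, the integral $\int_Yf\,p^*|\psi|$ is a constant times $\int_M[f]\,|\psi|$, which is finite by Lemma \ref{L2}. So $p^*\psi$ is locally integrable on every chart.

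Let $M_0\subset M$ be a small open set over which the universal bundle lifts to a family of vector bundles $E$. Let $\phi$ be a smooth half-density with compact support in $M_0$. Let $Q$ be the manifold of quotients $E\to T$, where $E\in M_0$ and $T$ has length $n$ and support in $\Delta$. Put $E'=\ker(E\to T)$. The support of $T$ defines a map $\chi:Q\to\operatorname{Sym}^n\Delta\subset\C^n$, and $Q$ is proper over $M_0\times\operatorname{Sym}^n\Delta$.

Let $\hat Q\to Q$ be the bundle of bases of $H^0(T)$. Multiplication by $z$ gives a map $A:\hat Q\to\mathfrak{gl}_n$, whose characteristic polynomial is $\chi$. The map
\[
(E',A):\hat Q\to\cB\times\mathfrak{gl}_n
\]
is smooth. Indeed, $E$ is recovered from $E'$ and $T$ by a class in $\operatorname{Ext}^1(T,E')$, and these spaces form a vector bundle. Twisting by line bundles does not change the image in $\cB$.

Where $T$ is cyclic, the residue pairing defining \eqref{BD} is perfect and varies holomorphically. It gives an isomorphism
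\[
q_2^*K\cong q_1^*K\otimes K^{\otimes2}_{Q/(M_0\times\operatorname{Sym}^n\Delta)},
\]
where the last bundle is the ratio of the canonical bundles. Non-cyclic matrices have codimension three, so the isomorphism extends to all of $Q$. Together with Lebesgue measure on $\C^n$, it turns $\phi(E)\psi(E')$ into a locally integrable density $\nu$ on $Q$. At distinct points $x_1,\dots,x_n$, the density of $\chi_*\nu$ is
\[
\int_M\phi\;H(x_1)\cdots H(x_n)\psi=0.
\]

Multiply $\nu$ by a smooth compactly supported function of $\chi$ which equals one near the point $n\cdot0$. Lift the result to $\hat Q$ by a smooth fibre density of mass one and proper support, and push it forward by $A$. We obtain a compactly supported function $u$ on $\mathfrak{gl}_n$. It is smooth, because $(E',A)$ is smooth and $\psi$ depends only on $E'$. Its push-forward under the characteristic polynomial is zero.

We claim that $u(0)=0$. Let $\mathfrak t$ be the diagonal matrices and $\mathfrak n$ the strictly upper triangular matrices. For a Schwartz function $h$ put
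\[
F_h(t)=\int_{U(n)}\int_{\mathfrak n}h\bigl(k(t+N)k^{-1}\bigr)\,dN\,dk,\qquad t\in\mathfrak t.
\]
The Schur decomposition gives
\[
\int_{\mathfrak{gl}_n}h=\mathrm{const}\int_{\mathfrak t}\prod_{i<j}|t_i-t_j|^2F_h(t)\,dt.
\]
Applying this to $u$ times functions of $\chi$, we see that the symmetrization of $F_u$ in $t$ vanishes. Take Fourier transforms with respect to $\operatorname{Re}\tr(AB)$. Since $\mathfrak n^\perp=\mathfrak t+\mathfrak n$, the function $F_{\hat u}$ is a multiple of $\widehat{F_u}$. So its symmetrization vanishes too. Thus $\int\hat u=0$, which proves the claim.

Finally, $A=0$ means that $E'=E(-x_0)$, where $x_0$ is the centre of $\Delta$. Then $E$ and $E'$ define the same $PGL_n$-bundle. Hence $u(0)=\int_{M_0}\rho\,\phi\,\psi$, for a smooth positive function $\rho$ independent of $\phi$. Since $\phi$ and $M_0$ are arbitrary, $\psi=0$.
\end{proof}

\item (The ground state.) Let $G$ be arbitrary again. The subharmonicity of fibre integrals used in \cite{Li} gives a geometric property of the top eigenfunction. Take $\lambda$ as in Step 2 of the proof of Theorem \ref{main}, so that $\Gr_\lambda(E)\to\cB$ is generically smooth for all $E\in\cU$. Consider the operator $T=H_\lambda(x)H_\lambda(x)^*$ on one connected component of $M$. It is compact, and its kernel is positive almost everywhere. By Jentzsch's theorem, its largest eigenvalue $\beta$ is simple and has a positive eigenfunction $\psi_0$.

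\begin{prop}
In local holomorphic frames of $K$ on $M$, the function $-\log\psi_0$ agrees almost everywhere with a plurisubharmonic function.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the set of elements of $\cH$ which, on every chart and in every holomorphic frame, agree almost everywhere with $e^{-\varphi}$ for some plurisubharmonic $\varphi$.

We first show that $\mathcal C$ is not empty. For a suitable $k$, finitely many sections $\theta_i$ of $K^{-k}$ on $\cB$ have no common zero on the semistable locus \cite{Fa}. Put $\psi=(\sum|\theta_i|^2)^{-1/2k}$. By \cite{Ra}, all stable bundles lie in the image of a compact subset $D$ of a chart $Y$ of the semistable locus. Let $f$ be a test section which is positive on $D$. Integrating only over a neighbourhood of the diagonal in $Y\times_\cB Y$, we see that $[f]$ is bounded below on $D$. Since $\psi$ is bounded on $D$, we get $\psi\le C[f]$ on $M$. So $\psi\in\mathcal C$ by Lemma \ref{L2}.

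Next, the Hecke operators preserve $\mathcal C$. Resolve $\overline{\Gr}_\lambda$ equivariantly, and let $L$ be the pull-back of its anticanonical bundle. By \eqref{BD}, an element of $\mathcal C$ defines a singular metric with nonnegative curvature on $L$, over the resulting smooth projective family above a chart. The adjoint bundle of $L$ on a fibre is represented by an effective exceptional divisor, so its space of sections is one dimensional. By the theorem of Berndtsson and P\u aun on relative Bergman kernels \cite[Theorem 0.1]{BP}, minus the logarithm of the fibre integral agrees almost everywhere with a plurisubharmonic function.

Thus $\psi_j=\beta^{-j}T^j\psi$ lies in $\mathcal C$ on the given component, and it converges in $\cH$ to a positive multiple of $\psi_0$. Every Hecke fibre above $M$ contains a point where the map to $M$ is a submersion. So, locally uniformly, $\psi_{j+1}$ is bounded below by a constant times the integral of $H_\lambda(x)^*\psi_j$ over a fixed small open set, and these integrals have a positive limit. The plurisubharmonic functions $-\log\psi_j$ are therefore locally bounded above. A subsequence converges almost everywhere to a finite limit, and that limit agrees almost everywhere with a plurisubharmonic function.
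\end{proof}

All the operators $H_\mu(y)H_\mu(y)^*$ commute with $T$ and preserve the component. So the line spanned by $\psi_0$ does not depend on the choices, and $-\sqrt{-1}\,\partial\bar\partial\log\psi_0$ is a canonical closed positive current on $M$.
\end{enumerate}

\end{document}
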